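\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[top=27mm, bottom=27mm, left=22mm, right=22mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{pgfplots}
\pgfplotsset{width=10cm,compat=1.9}
\usepackage{float}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\SCL}{\mathsf{SCL}}

\title{Worst-case polynomial intersection over prime fields has a perfect solution for any rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the optimal polynomial intersection problem one is given sets $S_1,\ldots,S_n\subseteq\F_p$ of density at least $\rho$, and seeks a codeword of a Reed--Solomon (RS) code of rate $R$ whose $i$th entry lies in $S_i$ for as many $i$ as possible. The problem is a candidate for quantum advantage, yet its worst-case optimum was unknown for most pairs $(R,\rho)$ with $R<1/2$. We show that for \emph{any} constant rate and density, any prime field, and any evaluation points, all the constraints can be satisfied once $n$ is large. Moreover, the number of perfect solutions equals its expectation for random sets up to a relative error of $(\frac{\sin\pi\rho}{\pi\rho}+o(1))^{Rn}$, and this error term is best possible. The proof applies an encoding argument, which exploits the linearity of the code, to the Fourier spectra of the sets.
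\end{abstract}

\section{Introduction}

How evenly a Reed--Solomon (RS) code \cite{RS60} is spread in its ambient space can be measured by counting its codewords in a product of sets. When the sets are small, this is the list-recovery problem, and one hopes to find few codewords. This paper is about the opposite regime, in which each set contains a constant fraction of the field, and one hopes to find as many codewords as chance predicts. We first fix the terminology.

Let $p$ be a prime, and let $\alpha_1,\ldots,\alpha_n\in\F_p$ be distinct. For $1\le k\le n$, the $[n,k]$-RS code with these evaluation points is
$$C=\{(Q(\alpha_1),\ldots,Q(\alpha_n)):Q\in\F_p[x],\ \deg Q<k\},$$
and its \emph{rate} is $k/n$. The \emph{density} of a set $S_i\subseteq\F_p$ is $\rho_i=|S_i|/p$.

\paragraph{Polynomial intersection.}
An instance of \emph{optimal polynomial intersection} (OPI) consists of an RS code of rate $R$ and sets $S_1,\ldots,S_n$ of density at least $\rho$. The \emph{satisfaction ratio} of a codeword $c$ is the fraction of indices with $c_i\in S_i$, and $c$ is a \emph{perfect solution} if this fraction is $1$. Interpolation attains the ratio $\rho+R(1-\rho)$. The problem drew wide attention when Jordan et al.\ \cite{DQI} gave a quantum algorithm that attains $\SCL_\rho(R/2)-o(1)$, where
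$$\SCL_\rho(a)=\Big(\sqrt{\rho(1-a)}+\sqrt{(1-\rho)a}\Big)^2\quad\text{for }a\le1-\rho,$$
and $\SCL_\rho(a)=1$ otherwise. To judge such an algorithm, one would like to know the optimum itself. Sun and Wootters \cite{SW26} state the question explicitly: given $R$ and $\rho$, what is the largest ratio $s^*$ that is attainable in \emph{every} instance?

A sequence of works, surveyed in \cite{SW26}, has raised the lower bound on $s^*$, and the best bounds are those of \cite{SW26}. They show that $s^*\ge\SCL_\rho(R)-o(1)$ in general, and that $s^*\ge1-(1-2\rho)(1-2R)-o(1)$ for $\rho<R\le1/2$. They obtain $s^*=1$ in three cases: $R>1/2$; $R+\rho>1$; and $R,\rho>1/2-\delta_0$, for an absolute constant $\delta_0>0$. For fixed $\rho$ and $R\to0$, the guaranteed ratio tends to the trivial value $\rho$.

\paragraph{Discrepancy of RS codes.}
A finer question concerns the number of perfect solutions. Define the \emph{discrepancy} of an instance by
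$$\mathrm{disc}(C;S_1,\ldots,S_n)=\left|\frac{|C\cap(S_1\times\cdots\times S_n)|}{p^k\rho_1\cdots\rho_n}-1\right|.$$
Such quantities were studied for random linear codes by Doron et al.\ \cite{DLMNRR}. In the terminology of \cite{SW26}, the discrepancy is \emph{near-optimal} if it is $e^{-\Omega(n)}$, and they prove that this holds in the three cases above. Building on work of Hwang, Maji, Shkredov, and Ye, they also prove it for every rate, provided that the evaluation points are random and $\log p=n^{\Omega(1)}$.

The value $1/2$ is not accidental. Nguyen \cite{Ngu24} showed, in the related setting of leakage from secret sharing, that the usual Fourier estimate fails below it. Gowers norms were used in \cite{Ngu24,Ngu26,SW26}, and the last two works cross this barrier by a small constant. Some assumption on the field is also unavoidable. Over $\F_{2^m}$, take a nonzero dual codeword $b$ and prescribe the trace of each $b_ic_i$ with $b_i\ne0$, so that the prescribed values add up to $1$. The sets then have density at least $1/2$, and there is no perfect solution.

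\subsection{Contribution}

We answer both questions over prime fields, for all constant rates and densities, with no assumption on the evaluation points or on the size of the field.

\begin{theorem}[Informal]\label{inf1}
For any $R,\rho\in(0,1)$ and large $n$, every OPI instance over a prime field has a perfect solution; that is, $s^*=1$. Moreover, for every $[n,k]$-RS code with $Rn\le k<n$, the largest discrepancy over all sets of density at least $\rho$ is $\big(\frac{\sin\pi\rho}{\pi\rho}+o(1)\big)^k$.
\end{theorem}

The precise statements are Theorem \ref{main} and Corollary \ref{opi}. Figure \ref{fig} and Table \ref{tab} compare them with the earlier bounds. They rest on our second result, stated precisely as Theorem \ref{inverse}, which identifies the only functions that can detect an RS code.

\begin{theorem}[Informal]\label{inf2}
Let $C$ be an RS code of constant rate $R$ over $\F_p$, and let $f_1,\ldots,f_n:\F_p\to\mathbb{C}$ be bounded. If the average of $\prod_if_i(c_i)$ over $c\in C$ has absolute value $e^{-O(n)}$ or more, then almost every $f_i$ correlates with a phase $e^{2\pi\sqrt{-1}P(x)/p}$, where $P$ is a polynomial of degree at most $\lceil2/R\rceil$.
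\end{theorem}

\begin{figure}[h!]
\centering
\begin{tikzpicture}
\begin{axis}[xlabel=Rate $R$,ylabel=Satisfaction ratio,legend pos=south east]
\addplot[domain=0:1,samples=100,color=red]{(sqrt(0.25*(1-x/2))+sqrt(0.375*x))^2};
\addlegendentry{\cite{DQI}}
\addplot[domain=0:0.25,samples=100,color=blue]{(sqrt(0.25*(1-x))+sqrt(0.75*x))^2};
\addlegendentry{\cite{SW26}}
\addplot[color=blue,forget plot] coordinates {(0.25,0.75) (0.5,1) (1,1)};
\addplot[color=green!60!black,very thick,dashed] coordinates {(0,1) (1,1)};
\addlegendentry{Cor. \ref{opi}}
\end{axis}
\end{tikzpicture}
\caption{Lower bounds on the worst-case optimum $s^*$ for $\rho=1/4$.}
\label{fig}
\end{figure}

One step of our proof resembles the method by which Goldberg, Shangguan, and Tamo \cite{GST}, extending Ferber, Kwan, and Sauermann \cite{FKS}, list-recover punctured RS codes. They attach a certificate to a bad event, use the linearity of the code to turn one certificate into many, and play this abundance against a short encoding. Here a certificate consists of codewords together with a dual codeword, and it records a large Fourier coefficient of a derivative of $f_i$ in almost every coordinate. By linearity, certificates can be added. Unless the Fourier coefficients lie along lines, addition produces more pairs than can be encoded, and lines correspond to polynomial phases. A second encoding argument then bounds the number of polynomial phases that matter. The induction that joins these steps is modeled on Peluse's degree lowering \cite{Pel19}.

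Apart from classical tools, we use one external result: the recent theorem that RS codes over prime fields are list-recoverable at every rate \cite{BCPZZ,Jer26}. Its relevance to OPI was discovered in \cite{SW26}. Our results are existential. We do not give an efficient algorithm for finding the solutions, and we do not estimate how large $n$ must be.

\renewcommand{\arraystretch}{1.4}
\begin{table}[H]
\centering\small
\begin{tabular}{|l||c|c|c|c|}
\hline
 & Points & Range & Ratio & Discrepancy\\
\hline\hline
\cite{DQI} & any & all $R,\rho$ & $\SCL_\rho(R/2)$ & -\\
\hline
\cite{SW26} & any & all $R,\rho$ & $\SCL_\rho(R)$ & -\\
\hline
\cite{SW26} & any & $\rho<R\le\frac12$ & $1-(1-2\rho)(1-2R)$ & -\\
\hline
\cite{SW26} & any & $R>\frac12$, or $R+\rho>1$, & $1$ & $e^{-\Omega(n)}$\\
 & & or $R,\rho>\frac12-\delta_0$ & & \\
\hline
\cite{SW26} & random & all $R,\rho$; $\log p=n^{\Omega(1)}$ & $1$ & $e^{-\Omega(n)}$\\
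\hline
Thm. \ref{main} & any & all $R,\rho$ & $1$ & $(\frac{\sin\pi\rho}{\pi\rho}+o(1))^k$\\
\hline
\end{tabular}
\caption{Results on worst-case OPI over prime fields. Ratios below $1$ hold up to $o(1)$, and the first two rows are achieved by quantum algorithms.}
\label{tab}
\end{table}

\section{Definitions and background}\label{background}

All RS codes are over a prime field $\F_p$, so $p\ge n$. Constants and $o(\cdot)$ terms, the latter as $n\to\infty$, depend only on the parameters fixed in the statement at hand. They never depend on $p$, the evaluation points, or the functions. A function is \emph{$1$-bounded} if its absolute value is at most $1$. We write $e_p(x)=e^{2\pi\sqrt{-1}x/p}$ and $\widehat f(\xi)=\E_xf(x)e_p(-\xi x)$, and for $f_1,\ldots,f_n:\F_p\to\mathbb{C}$ we put
$$Z_C(f)=\E_{c\in C}\prod_{i=1}^nf_i(c_i).$$

In an $[n,k]$-RS code $C$, any $k$ coordinates of a random codeword are uniform and independent, and a word of $C^\perp$ is determined by any $n-k$ of its coordinates. For a nonzero polynomial $D$ with $\deg D+k'\le k$, define the subcode
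$$C(D,k')=\{(D(\alpha_i)Q(\alpha_i))_{i\in[n]}:\deg Q<k'\}.$$
On a coset of it, the coordinates with $D(\alpha_i)=0$ are constant. After deleting them and making an invertible affine substitution in each remaining coordinate, the coset becomes an RS code of dimension $k'$. We call this \emph{restricting} to the coset. Conditioning on the coordinates in a set $E$ with $|E|<k$ is the case $D=\prod_{i\in E}(x-\alpha_i)$ and $k'=k-|E|$.

We need only the zero-error case of the list-recovery theorem.

\begin{theorem}[{\cite[Theorem 1.1]{Jer26}, following \cite{BCPZZ}; see also \cite[Theorem 2.3]{SW26}}]\label{LR}
For every $R\in(0,1)$ and $\ell\in\mathbb{N}$ there is a constant $A$ such that the following holds for large $n$. An RS code of length $n$ and dimension at most $(1-R)n$ over a prime field has at most $n^A$ codewords in any product of $n$ sets of size at most $\ell$.
\end{theorem}

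The dual of an $[n,k]$-RS code is an $[n,n-k]$-RS code with rescaled coordinates. Deleting a set $E$ of coordinates from the dual therefore gives the following form.
\begin{quote}
(LR) If $k\ge Rn$ and $|E|\le k/2$, then for any sets $\cL_i$ of size at most $\ell$, at most $n^{O(1)}$ words $b\in C^\perp$ satisfy $b_i\in\cL_i$ for all $i\notin E$.
\end{quote}

\paragraph{Gowers norms.}
For a function $f$ on a finite abelian group $G$, let $\Delta_hf(x)=f(x)\overline{f(x+h)}$, and let $\Delta_z=\Delta_{z_1}\cdots\Delta_{z_m}$ for $z\in G^m$. The Gowers norms are defined by
$$\|f\|_{U^d}^{2^d}=\E_{z\in G^{d-1}}\Big|\E_x\Delta_zf(x)\Big|^2 .$$
They are seminorms, they increase with $d$, they are at most $\|f\|_\infty$, and they multiply under tensor products. Also $\|f\|_{U^{d+1}}^{2^{d+1}}=\E_h\|\Delta_hf\|_{U^d}^{2^d}$, and hence $\E_h\|\Delta_hf\|_{U^d}\le\|f\|_{U^{d+1}}^2$. We use the standard consequence of $m$ applications of the Cauchy--Schwarz inequality (see \cite{TV06}). If $\pi_l:G_l\to G$ are surjective homomorphisms, $x\in G$, and $\beta_l(a_1,\ldots,a_m)$ is $1$-bounded and independent of $a_l$, then
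\begin{equation}\label{box}
\Big|\E_{a_1\in G_1,\ldots,a_m\in G_m}f\Big(x+\sum_{l=1}^m\pi_l(a_l)\Big)\prod_{l=1}^m\beta_l(a_1,\ldots,a_m)\Big|\le\|f\|_{U^m}.
\end{equation}
We also use Weil's bound \cite{Wei48}: $|\E_xe_p(P(x))|\le\deg P/\sqrt p$ whenever $1\le\deg P<p$.

The next definition is a variant of Tao's uniformly almost periodic functions \cite{Tao06}.

\begin{definition}
Let $\B_0$ be the set of constant $1$-bounded functions on $\F_p$. For $d\ge1$, let $\B_d$ be the convex hull of the functions $x\mapsto\E_{u\in\F_p}\psi_u(x)g(x+u)$, where $\psi_u\in\B_{d-1}$ for all $u$ and $g$ is $1$-bounded.
\end{definition}

\begin{lemma}\label{Bd}
\begin{enumerate}
\item[(a)] $\B_d$ is closed under conjugation, invertible affine substitutions, and products. It contains $e_p(P)$ whenever $\deg P\le d$.
\item[(b)] For every $1$-bounded $f$ there is $W\in\B_d$ with $\E f\overline W=\|f\|_{U^{d+1}}^{2^{d+1}}$.
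\item[(c)] If $C\subseteq\F_p^n$ is a subspace, $F:C\to\mathbb{C}$, and $W_1,\ldots,W_n\in\B_d$, then $|\E_{c\in C}F(c)\prod_iW_i(c_i)|\le\|F\|_{U^{d+1}(C)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All parts are clear for $d=0$, and we use induction on $d$.

(a) The first two closure properties are immediate. The product of two generating functions is $\E_v\E_u(\psi_u\psi'_{u+v})(x)\,g(x+u)g'(x+u+v)$, an average over $v$ of generating functions. For $e_p(P)$, take $g=e_p(P)$ and $\psi_u=\Delta_ug$.

(b) Choose $\psi_u\in\B_{d-1}$ for the function $\Delta_uf$, and let $W(x)=\E_u\psi_u(x)f(x+u)$.

(c) By convexity we may assume that $\prod_iW_i(c_i)=\E_{u\in\F_p^n}\Psi_u(c)G(c+u)$, where $G$ is $1$-bounded and each $\Psi_u$ is a tensor product of members of $\B_{d-1}$. The average in question equals $\E_{y\in\F_p^n}G(y)\E_cF(c)\Psi_{y-c}(c)$. By Cauchy--Schwarz, its absolute value squared is at most
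$$\E_{h\in C,\,u\in\F_p^n}\ \E_{c\in C}\Delta_hF(c)\,\Psi_u(c)\overline{\Psi_{u-h}(c+h)}.$$
By (a) and induction, this is at most $\E_h\|\Delta_hF\|_{U^d(C)}\le\|F\|^2_{U^{d+1}(C)}$.
\end{proof}

For a fixed integer $s$ and $0\le d\le s$, define
$$\|f\|_{[d]}=\max_{\deg P\le s}\|f\,e_p(P)\|_{U^{d+1}}.$$
This seminorm is unchanged by invertible affine substitutions, and by multiplication with $e_p(P)$ for $\deg P\le s$. Note that $\|f\|_{[0]}$ is the largest correlation of $f$ with such a phase. The following decomposition is proved by the boosting argument of \cite{TTV09}.

\begin{lemma}\label{reg}
For all $s,d$ and $\delta\in(0,1)$ there is $M$ such that every $1$-bounded $f$ on $\F_p$ can be written as $u+v$, where $|u|\le2$, $\|v\|_{[d]}\le\delta$, and $u=\sum_{j=1}^Ma_je_p(P_j)W_j$ with $|a_j|\le M$, $\deg P_j\le s$, and $W_j\in\B_d$.
\end{lemma}

\begin{proof}
Put $\theta=2(\delta/4)^{2^{d+1}}$ and start with $u=0$. If $\|f-u\|_{[d]}>\delta/2$, then Lemma \ref{Bd}(b), applied to $(f-u)/2$ times a phase, gives $\varphi=e_p(P)W$ with $\E(f-u)\overline\varphi\ge\theta$. Replace $u$ by the pointwise projection of $u+\theta\varphi$ onto the unit disc. This lowers $\E|f-u|^2$ by at least $\theta^2$, so the process stops after $t\le\theta^{-2}$ steps. The final $u$ is a continuous function of $\varphi_1,\ldots,\varphi_t$, and this function depends only on $t$ and $\theta$. Approximate it within $\delta/2$ by a polynomial in the $\varphi_j$ and their conjugates, and use Lemma \ref{Bd}(a).
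\end{proof}

\paragraph{Sumsets in the plane.}
For a set $X$ in an abelian group, $LX$ denotes the $L$-fold sumset $X+\cdots+X$. A set in $\F_p^2$ is a \emph{graph} if it meets each vertical line $\{x\}\times\F_p$ at most once. Both lemmas below follow quickly from classical theorems, which can be found in \cite{Gow01,TV06}.

\begin{lemma}\label{cover}
For every $\tau\in(0,1)$ there is $K$ such that, for every $1$-bounded $f$ on $\F_p$, the set $\Gamma(f)=\{(x,\xi):|\widehat{\Delta_xf}(\xi)|^2\ge\tau\}$ can be partitioned into a remainder of at most $\tau p$ points and at most $K$ graphs $X$ with the following property: for every $L$, the set $LX$ has at most $K^{L+1}$ points on each vertical line.
\end{lemma}

\begin{proof}
By Parseval's identity, $\Gamma(f)$ has at most $1/\tau$ points on each vertical line. So if more than $\tau p$ points are not yet covered, they contain a graph with at least $\tau^2p$ points. Gowers \cite[Proposition 6.1]{Gow01} showed that a graph over which $\sum|\widehat{\Delta_xf}(\xi)|^2\ge ap$ contains at least $a^4p^3$ solutions of $y_1+y_2=y_3+y_4$; here $a=\tau^3$. By the Balog--Szemer\'edi--Gowers theorem, the graph has a subset $X$ with $|X|\ge p/K_0$ and $|X+X|\le K_0|X|$, where $K_0=K_0(\tau)$. Remove $X$ and repeat. There are at most $K_0/\tau$ rounds. If $V\subseteq LX$ lies on a vertical line, then $|V||X|=|V+X|$ since $X$ is a graph. Pl\"unnecke's inequality bounds this by $|(L+1)X|\le K_0^{L+1}|X|$.
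\end{proof}

\begin{lemma}\label{kneser}
Let $L\le p$, and let $Y_1,\ldots,Y_L\subseteq\F_p^2$ be graphs, none of which is contained in a line. Then $|Y_1+\cdots+Y_L|\ge\frac L2\min_a|Y_a|$.
\end{lemma}

\begin{proof}
Let $H$ be the stabilizer of the sumset. Kneser's theorem bounds the size of the sumset from below by $\sum_a|Y_a+H|-(L-1)|H|$. If $H=0$, this is at least $L(\min_a|Y_a|-1)$. If $H$ is a line, each $Y_a$ meets two of its cosets, and the bound is at least $(L+1)p$. Otherwise the sumset has $p^2\ge Lp$ points. Since $2\le|Y_a|\le p$, the lemma holds in all three cases.
\end{proof}

\section{Results and proofs}

We begin with the main technical theorem, which contains the first encoding argument. From it we derive Theorem \ref{inf2}. We then count polynomial phases, and combine the two to obtain Theorem \ref{inf1}. For $h=(h_1,\ldots,h_m)\in C^m$, we write $h[i]\in\F_p^m$ for the vector of $i$th coordinates.

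\begin{theorem}\label{encoding}
For $R,\gamma,\eta\in(0,1)$ and $d\ge1$ there is $\delta>0$ such that the following holds for large $n$. Let $C$ be an $[n,k]$-RS code with $k\ge Rn$, and let $f_1,\ldots,f_n$ be $1$-bounded functions with
\begin{equation}\label{star}
\E_{h\in C^{d-1}}\ \sum_{b\in C^\perp}\ \prod_{i=1}^n\big|\widehat{\Delta_{h[i]}f_i}(b_i)\big|^2\ge\eta^n.
\end{equation}
Then every $T\subseteq[n]$ with $|T|\ge\gamma n$ contains an index $i$ such that $\|f_i\,e_p(\lambda x^d)\|_{U^d}>\delta$ for some $\lambda\in\F_p$.
\end{theorem}

\begin{proof}
We may assume that $\gamma\le R$. Put $m=d-1$, $\beta=\gamma/(8d)$, and $t=\lceil\beta n\rceil$, so that $2t\le k/2$. Choose $\tau\in(0,1)$ with $2\tau^\beta\le\eta/2$. For $z\in\F_p^m$ let $w_i(z,\xi)=|\widehat{\Delta_zf_i}(\xi)|^2$, and note that $\sum_\xi w_i(z,\xi)\le1$. Let $\Gamma_i=\{(z,\xi):w_i(z,\xi)\ge\tau\}$.

Call a pair $(h,b)\in C^m\times C^\perp$ a \emph{certificate}, and give it the \emph{mass} $p^{-km}\prod_iw_i(h[i],b_i)$. By \eqref{star}, the total mass is at least $\eta^n$. Each of the following two families has mass at most $2^n\tau^t\le(\eta/2)^n$.
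\begin{enumerate}
\item[(I)] The certificates with $(h[i],b_i)\notin\Gamma_i$ for at least $t$ indices. Indeed, fix $t$ such indices. They contribute a factor of at most $\tau^t$. Since $b$ is determined by its other coordinates, the sum over $b$ of the remaining factors is at most $1$.
\item[(II)] Given sets $V_i\subseteq\F_p^m$ of density at most $\tau$, the certificates with $h[i]\in V_i$ for at least $t$ indices. Indeed, any $t$ of the vectors $h[i]$ are uniform and independent, and for each $h$ the sum over $b$ is at most $1$.
\end{enumerate}

For $l\in[m]$, an \emph{$l$-slice} of $\Gamma_i$ is the subset of $\F_p^2$ obtained by fixing all entries of $z$ other than $z_l$. It has the form $\Gamma(f)$, where $f$ is a derivative of $f_i$. Given $\zeta>0$, call a point of $\Gamma_i$ \emph{$l$-rich} if, within its $l$-slice, it lies on a line containing at least $\zeta p$ points of the slice. Otherwise call it \emph{$l$-poor}.

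\begin{claim}\label{poor}
There is a constant $\zeta>0$ such that, for each $l\in[m]$, the certificates for which $(h[i],b_i)$ is an $l$-poor point of $\Gamma_i$ for at least $2t$ indices have mass at most $3(\eta/2)^n$.
\end{claim}

\begin{proof}
Suppose that the mass is larger; the value of $\zeta$ will be specified below. Partition every $l$-slice by Lemma \ref{cover}. Discard the certificates in (I), and those with at least $t$ coordinates in remainders, which form a family of type (II). A mass of at least $(\eta/2)^n$ is left.

By averaging, fix the codewords $h_{l'}$ for $l'\ne l$, and write $h$ for $h_l$. Next, pigeonhole over the part that contains each coordinate, and over a choice of $t$ poor coordinates that are not in remainders. There are at most $(2K+1)^n$ possibilities. We obtain sets $E,I\subseteq[n]$, graphs $X_i$ as in Lemma \ref{cover}, and a set $A\subseteq C\times C^\perp$ such that:
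\begin{itemize}
\item $|E|<2t$, $|I|=t$, and $I\cap E=\emptyset$;
\item every $(h,b)\in A$ has $(h_i,b_i)\in X_i$ for all $i\notin E$, and this point is poor for all $i\in I$;
\item $|A|\ge\eta_1^np^k$, where $\eta_1=\eta/(4K+2)$.
\end{itemize}
The last item uses $w_i\le1$. Note that $\eta_1$ does not depend on $\zeta$. We now estimate $|LA|$ in two ways, for a constant $L\ge2$.

\paragraph{Encoding.} Since $C$ and $C^\perp$ are linear, $LA\subseteq C\times C^\perp$. Encode $(h,b)\in LA$ as follows.
\begin{enumerate}
\item Write down $h$. There are $p^k$ possibilities.
\item For $i\notin E$ we have $(h_i,b_i)\in LX_i$, so $h$ confines $b_i$ to a list of size at most $K^{L+1}$. By (LR), only $n^{O(1)}$ dual codewords are consistent with these lists. Write down the index of $b$ among them.
\end{enumerate}
The encoding is injective, and so
\begin{equation}\label{upper}
|LA|\le p^kn^{O(1)},
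\end{equation}
where the exponent depends on $L$.

\paragraph{Counting.} Write each element of $A$ as a word of $t+1$ letters. The first $t$ letters are the pairs $(h_i,b_i)$ for $i\in I$, and the last letter consists of all the other coordinates. Because the $X_i$ are graphs, $h$ determines $b$ outside $E$, and hence determines $b$. So a prefix of length $j-1$ can be continued by at most $N_j$ letters, where $N_j=p$ for $j\le t$ and $N_{t+1}=p^{k-t}$.

We first make these numbers uniform. For $j=t+1,t,\ldots,1$ in turn, sort the surviving prefixes of length $j-1$ by the integer $a\ge0$ for which their number of next letters lies in $(2^{-a-1}N_j,2^{-a}N_j]$. Since $\sum_a2^{-a/2}<4$, some class $a_j$ accounts for at least a $2^{-a_j/2}/4$ fraction of the surviving words. Keep only these words. This does not affect the continuations of longer surviving prefixes. The final set $A'$ satisfies
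$$\eta_1^np^k\,4^{-t-1}2^{-\sum_ja_j/2}\le|A'|\le p^k2^{-\sum_ja_j}.$$
Therefore $\sum_ja_j\le K_1n$, where $K_1=2\log_2(1/\eta_1)+4$. Call $j\le t$ \emph{wide} if $a_j\le2K_1/\beta$. At least $t/2$ indices are wide. We set $\zeta=2^{-2K_1/\beta-1}$.

Now build elements of $LA'$ letter by letter, maintaining $L$ prefixes of words of $A'$ whose sum is the prefix built so far. If $Y_1,\ldots,Y_L$ are their sets of next letters, the next letter may be any element of $Y_1+\cdots+Y_L$; we fix one representation of it in order to extend the $L$ prefixes. There are always at least $2^{-a_j-1}N_j$ choices. If $j$ is wide, each $Y_a$ is a graph consisting of more than $\zeta p$ poor points, so it is not contained in a line. Lemma \ref{kneser} then improves the bound by a factor of $L/2$. Different choices give different words, and thus
$$|LA|\ge(L/2)^{\beta n/2}\,2^{-(K_1+1)n}p^k.$$
For a large enough constant $L$ and large $n$, this contradicts \eqref{upper}.
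\end{proof}

Discard the certificates in (I), and those in Claim \ref{poor} for every $l$. The remaining mass exceeds $(\eta/2)^n$. Each remaining certificate has at least $|T|-(2m+1)t\ge t$ indices $i\in T$ at which $(h[i],b_i)$ belongs to $\Gamma_i$ and is $l$-rich for all $l$. By (II), there are $i\in T$, a set $V\subseteq\F_p^m$ of density greater than $\tau$, and a map $\xi:V\to\F_p$ such that each $(z,\xi(z))$ belongs to $\Gamma_i$ and is $l$-rich for all $l$.

\begin{claim}\label{affine}
There are a constant $\epsilon>0$ and a polynomial $Q(z_1,\ldots,z_m)$, of degree at most $1$ in each variable, such that $(z,Q(z))\in\Gamma_i$ for at least $\epsilon p^m$ points $z$.
\end{claim}

\begin{proof}
A slice has at most $p/\tau$ points, and two lines share at most one point. So for large $p$, at most $r=2/(\tau\zeta)$ lines contain $\zeta p$ points of a given slice, and none of them is vertical. Number these lines in each slice. By pigeonhole there is $V'\subseteq V$, of density at least $\epsilon_0=\tau r^{-m}$, such that for each $l$ all the points $(z,\xi(z))$ with $z\in V'$ lie on the line with one and the same number in their $l$-slice. Thus $\xi$ is affine on the intersection of $V'$ with any axis-parallel line.

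Choose $z',z'',z\in\F_p^m$ at random. By $m$ applications of H\"older's inequality, the grid $\prod_l\{z'_l,z''_l,z_l\}$ lies in $V'$ with probability at least $\epsilon_0^{3^m}$. Hence we can fix $z'$ and $z''$, differing in every coordinate, for which this holds for at least an $\epsilon=\epsilon_0^{3^m}/2$ fraction of all $z$. Let $Q$ be the polynomial of degree at most $1$ in each variable that agrees with $\xi$ on $\prod_l\{z'_l,z''_l\}$. Interpolating one variable at a time shows that $Q=\xi$ on each of these grids, and in particular at $z$.
\end{proof}

By Claim \ref{affine},
$$\tau\epsilon\le\E_z\big|\widehat{\Delta_zf_i}(Q(z))\big|^2=\E_{x,y,z}\Delta_z\Delta_yf_i(x)\,e_p(Q(z)y).$$
Choose $\lambda$ so that $(-1)^dd!\,\lambda$ is the coefficient of $z_1\cdots z_m$ in $Q$, and let $f=f_i\,e_p(\lambda x^d)$. The right-hand side is then the average of $\Delta_z\Delta_yf(x)$ times phases, each of which is independent of some $z_l$. If $m=0$, it equals $\|f\|_{U^1}^2$. If $m\ge1$, apply \eqref{box} for fixed $x$ and $y$, noting that the only factor involving all the $z_l$ is $\Delta_yf(x+z_1+\cdots+z_m)$ or its conjugate. This bounds the average by $\E_y\|\Delta_yf\|_{U^m}\le\|f\|_{U^d}^2$. The theorem follows with $\delta=\tau\epsilon/2$.
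\end{proof}

To reach the hypothesis \eqref{star}, we must be able to remove polynomial phases of high degree. The next lemma does so by passing to a subcode. Its proof uses the monotonicity of analytic rank under restriction, as in \cite{Lov19}.

\begin{lemma}\label{hankel}
For $R,\eta\in(0,1)$ and $r\ge2$ there is $K$ such that the following holds for large $n$. Let $C$ be an $[n,k]$-RS code with $k\ge Rn$, let $T\subseteq[n]$, and let $F$ be a $1$-bounded function of $c_T=(c_i)_{i\in T}$. For $i\notin T$, let $P_i$ be a polynomial of degree at most $r$, with coefficient $\lambda_i$ at $x^r$.
\begin{enumerate}
\item[(a)] If $\|F(c_T)\,e_p(\sum_{i\notin T}P_i(c_i))\|_{U^r(C)}\ge\eta^n$, then there are a nonzero polynomial $D$ with $p^{\deg D}\le K^n$ and a word $b\in C^\perp$ such that $b_i=\lambda_iD(\alpha_i)$ for all $i\notin T$.
\item[(b)] For any such $D$ and $b$, we have $\deg D=o(n)$, and one can define $\lambda_i$ for $i\in T$ so that $\sum_{i=1}^n\lambda_ih_i^r=0$ for all $h\in C(D,\lfloor k/2r\rfloor)$.
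\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $C_T=\{c\in C:c_T=0\}$. Call $(h_1,\ldots,h_{r-1})\in C^{r-1}$ \emph{good} if the linear form $c\mapsto\sum_{i\notin T}\lambda_ih_{1,i}\cdots h_{r-1,i}c_i$ vanishes on $C_T$. If a tuple is not good, the corresponding derivative of our function averages to zero on every coset of $C_T$. So a random tuple is good with probability at least $\theta=\eta^{2^rn}$.

Let $t\ge0$ be the least integer with $p^{t+1}>r/\theta$. Then $p^t\le r/\theta$, and $t=o(n)$ because $p\ge n$. When all but one of the $h_l$ are fixed, the good values of the remaining one form a subspace. Its density cannot drop when we intersect with another subspace. We may therefore restrict the $h_l$, one at a time, to polynomials of degree at most $t$, and the probability stays at least $\theta$. The probability that one of them is zero is less than $\theta$. Hence some good tuple consists of nonzero polynomials. Their product $D$ satisfies $p^{\deg D}\le(r/\theta)^{r-1}$. Finally, a vector on $[n]\setminus T$ that is orthogonal to $C_T$ extends to a word of $C^\perp$.

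(b) The degree bound follows from $p\ge n$. For $i\in T$, put $\lambda_i=b_i/D(\alpha_i)$ if $D(\alpha_i)\ne0$, and $\lambda_i=0$ otherwise. If $h_i=(DQ)(\alpha_i)$ with $\deg Q<k/2r$, then $\sum_i\lambda_ih_i^r=\sum_ib_i(D^{r-1}Q^r)(\alpha_i)$. This is zero, since $\deg(D^{r-1}Q^r)<k$.
\end{proof}

We can now prove the precise form of Theorem \ref{inf2}.

\begin{theorem}\label{inverse}
Let $R,\gamma,\eta\in(0,1)$ and $s=\lceil2/R\rceil$. There is $\delta>0$ such that the following holds for large $n$. If $C$ is an $[n,k]$-RS code with $k\ge Rn$, and $f_1,\ldots,f_n$ are $1$-bounded functions of which at least $\gamma n$ satisfy $\|f_i\|_{[0]}\le\delta$, then $|Z_C(f)|\le\eta^n$.
\end{theorem}

\begin{proof}
Fix $R$, and let $\mathrm H(d)$ be the assertion of the theorem, for all $\gamma$ and $\eta$, with $\|\cdot\|_{[d]}$ in place of $\|\cdot\|_{[0]}$. We prove $\mathrm H(d)$ by downward induction on $d$. Put $R'=R/(2(3s)^s)$. Decreasing $\gamma$ only strengthens the assertion, so we assume that $\gamma\le R'/2$. Let $T$ be a set of $\lceil\gamma n\rceil$ indices at which the hypothesis holds.

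For $d=s$, split $[n]\setminus T$ into $s+1$ blocks of size at most $k/2$, and let $C_l$ be the subcode that vanishes on the $l$th block. Each $C_l$ projects onto $\F_p^T$. Write a random codeword as a random codeword plus independent random elements of $C_1,\ldots,C_{s+1}$. Then \eqref{box} gives $|Z_C(f)|\le\prod_{i\in T}\|f_i\|_{U^{s+1}}\le\delta^{\gamma n}$, which proves $\mathrm H(s)$.

Now let $1\le d\le s$ and assume $\mathrm H(d)$. Suppose that $\|f_i\|_{[d-1]}\le\delta$ for all $i\in T$, but $|Z_C(f)|>\eta^n$. None of the constants below depends on $\delta$.

\paragraph{Step 1: structure outside $T$.}
Let $\delta'$ be given by $\mathrm H(d)$ for the parameters $R/2$ and $\eta/7$. For $i\notin T$, write $f_i=u_i+v_i$ by Lemma \ref{reg} with $\|v_i\|_{[d]}\le\delta'$, and note that $|v_i|\le3$. Expand $Z_C(f)$ according to the set $E$ of indices at which $v_i$ is chosen. By $\mathrm H(d)$, the terms with $|E|\ge Rn/2$ contribute at most $(6\eta/7)^n\le\eta^n/2$ in total. So some term with $|E|<Rn/2$ has absolute value at least $\eta^n/2^{n+1}$.

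In this term, expand each $u_i$ into its $M$ summands and keep the largest resulting product. Then condition on the best value of $c_E$. We obtain an RS code of length at least $n/2$ and dimension at least $Rn/2$, again denoted by $C$, such that
\begin{equation}\label{structured}
\Big|\E_{c\in C}\prod_{i\in T}f_i(c_i)\prod_{i\notin T}e_p(P_i(c_i))W_i(c_i)\Big|\ge\eta_1^n,
\end{equation}
where $\eta_1>0$ is a constant, $\deg P_i\le s$, and $W_i\in\B_d$. Here and below, restrictions change the functions by affine substitutions, which preserve $\B_d$ and $\|\cdot\|_{[d-1]}$.

\paragraph{Step 2: removing the phases.}
Suppose that \eqref{structured} holds with all $\deg P_i\le r$, where $d<r\le s$. By Lemma \ref{Bd}(c), the hypothesis of Lemma \ref{hankel}(a) holds with $F=\prod_{i\in T}f_i$. Let $C'$ and $\lambda_i$ be the subcode and the coefficients from part (b). The bound \eqref{structured} remains true on some coset $c_0+C'$. Write $c=c_0+h$, and multiply the integrand by $\prod_ie_p(-\lambda_ih_i^r)$, which equals $1$. Outside $T$, this cancels the terms of degree $r$. On $T$, it multiplies $f_i$ by a phase of degree at most $s$, which does not change $\|f_i\|_{[d-1]}$. Restrict to this coset. We lose $o(n)$ coordinates, and the dimension drops by a factor of at most $3s$.

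After performing this for $r=s,\ldots,d+1$, all $P_i$ have degree at most $d$, and we absorb $e_p(P_i)$ into $W_i$ by Lemma \ref{Bd}(a). The code now has length $n'\ge n/3$ and dimension at least $R'n$, and $\gamma n/2\le|T|\le R'n$.

\paragraph{Step 3: passing to a random coset.}
By convexity, we may assume that $W_i(x)=\E_u\psi_{i,u}(x)g_i(x+u)$ with $\psi_{i,u}\in\B_{d-1}$ and $g_i$ $1$-bounded. Put $g_i=f_i$ for $i\in T$, and let $G(y)=\prod_ig_i(y_i)$. By \eqref{structured} and Lemma \ref{Bd}(c) for $\B_{d-1}$,
$$\E_u\|G(u+\cdot)\|_{U^d(C)}\ge\eta_1^n,$$
where $u\in\F_p^{n'}$ is zero on $T$ and uniform elsewhere. Adding a codeword to $u$ does not change the norm. Since $|T|$ is at most the dimension, the sum of $u$ and a random codeword is uniform on $\F_p^{n'}$. Therefore, by Jensen's inequality and Parseval's identity,
$$\eta_1^{2^dn}\le\E_{h\in C^{d-1}}\ \E_{y\in\F_p^{n'}}\Big|\E_{c\in C}\Delta_hG(y+c)\Big|^2=\E_{h\in C^{d-1}}\sum_{b\in C^\perp}\prod_i\big|\widehat{\Delta_{h[i]}g_i}(b_i)\big|^2.$$
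Theorem \ref{encoding}, with the parameters $R'$, $\gamma/2$, and $\eta_1^{3\cdot2^d}$, now gives a constant $\delta_1>0$ and an index $i\in T$ with $\|f_i\|_{[d-1]}>\delta_1$. Taking $\delta=\delta_1$ yields a contradiction, and so $\mathrm H(d-1)$ holds.
\end{proof}

It remains to handle polynomial phases. Lemma \ref{hankel} attaches a polynomial $D$ to each phase that matters, but there may be exponentially many such $D$, so we cannot simply apply (LR) to each of them. A second encoding argument, which again adds certificates to one another, avoids this loss.

\begin{lemma}\label{rational}
Fix $R\in(0,1)$ and $K,M\ge2$. Let $C$ be an $[n,k]$-RS code with $k\ge Rn$, and let $\cL_1,\ldots,\cL_n\subseteq\F_p$ have size at most $M$. Let $\Lambda$ be the set of $\lambda\in\prod_i\cL_i$ such that $(\lambda_iD(\alpha_i))_i\in C^\perp$ for some nonzero polynomial $D$ with $p^{\deg D}\le K^n$. Then $|\Lambda|\le e^{o(n)}$.
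\end{lemma}

\begin{proof}
Assume that $\Lambda\ne\emptyset$, and let $m=\lfloor n\log K/\log p\rfloor=o(n)$. Put $\Phi_\lambda=\sum_i\lambda_i/(x-\alpha_i)$, viewed as a Laurent series in $1/x$. For any polynomial $D$, the coefficient of $x^{-j-1}$ in $D\Phi_\lambda$ is $\sum_i\lambda_iD(\alpha_i)\alpha_i^j$. So for each $\lambda\in\Lambda$ there is a rational function $\phi_\lambda$, with a reduced monic denominator $D_\lambda$ of degree at most $m$, such that
\begin{equation}\label{pade}
\Phi_\lambda-\phi_\lambda=O(x^{-k-1}).
\end{equation}
Multiplying \eqref{pade} by $D_\lambda$ shows that $(\lambda_iD_\lambda(\alpha_i))_i$ is orthogonal to the RS code of dimension $k-m$. By (LR), and allowing $M$ choices at each root of $D_\lambda$, at most $M^mn^{O(1)}=e^{o(n)}$ vectors $\lambda$ share the same denominator.

A \emph{pole} of a rational function is a pair $(\pi,j)$, with $\pi$ monic and irreducible and $j\ge1$, such that $\pi^j$ divides the reduced denominator. Its degree is $\deg\pi$, and the denominator is the product of $\pi$ over all poles. Fix constants $J\in\mathbb{N}$ and $\theta>0$. Call a pair \emph{popular} if it is a pole of $\phi_\lambda$ for at least a $\theta$ fraction of $\Lambda$. The popular pairs have total degree at most $m/\theta$.

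Let $\lambda^1,\ldots,\lambda^J$ be independent uniform elements of $\Lambda$. We bound their entropy by encoding them.

\paragraph{Encoding.}
\begin{enumerate}
\item Write down $\sigma=\sum_a\lambda^a$. Each coordinate has at most $(J+1)^M$ possible values. By \eqref{pade}, $\sigma$ determines $\phi=\sum_a\phi_{\lambda^a}$. Indeed, the difference of two candidates is $O(x^{-k-1})$ and has a denominator of degree at most $2Jm\le k$, so it is zero.
\item For each $a$, specify which popular pairs, and which poles of $\phi$, are poles of $\phi_{\lambda^a}$. This takes at most $m/\theta+Jm=o(n)$ bits.
\item For each $a$, write down the product of $\pi$ over the remaining poles of $\phi_{\lambda^a}$. A pole of exactly one summand is a pole of $\phi$. So each remaining pole is unpopular and is also a pole of another summand. The product therefore has expected degree at most $J\theta m$, and entropy at most $\log(m+1)+J\theta m\log p\le J\theta n\log K+o(n)$.
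\item The previous steps determine $D_{\lambda^a}$. Write down $\lambda^a$ among the $e^{o(n)}$ vectors with this denominator.
\end{enumerate}
The tuple has entropy $J\log|\Lambda|$, and hence
$$\frac{\log|\Lambda|}n\le\frac{M\log(J+1)}J+J\theta\log K+o(1).$$
The lemma follows by taking $J$ large and then $\theta$ small.
\end{proof}

For $P=(P_1,\ldots,P_n)$, write $\mathcal E_C(P)=\E_{c\in C}e_p(\sum_iP_i(c_i))$.

\begin{lemma}\label{ell1}
Fix $R\in(0,1)$, $M\ge2$, and $r\ge1$. Let $C$ be an $[n,k]$-RS code with $k\ge Rn$. For each $i$, let $\mathcal P_i$ be a set of at most $M$ polynomials of degree at most $r$, no two of which differ by a constant. Then $\sum_{P\in\prod_i\mathcal P_i}|\mathcal E_C(P)|\le e^{o(n)}$.
\end{lemma}

\begin{proof}
We use induction on $r$. For $r=1$, a term is nonzero only if its vector of linear coefficients lies in $C^\perp$, and (LR) applies.

Let $r\ge2$. The terms smaller than $M^{-n}$ contribute at most $1$. For any other term, Lemma \ref{hankel}(a) with $T=\emptyset$ shows that the vector $\lambda$ of coefficients of $x^r$ lies in a set $\Lambda$ as in Lemma \ref{rational}. It thus suffices to bound the sum over the tuples $P$ with one fixed $\lambda\in\Lambda$.

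Let $C'$ be the subcode given for $\lambda$ by Lemma \ref{hankel}(b). By the triangle inequality, it is enough to bound the corresponding sum on each coset $c_0+C'$. There we may replace $P_i(c_{0,i}+h_i)$ by $P_i(c_{0,i}+h_i)-\lambda_ih_i^r$. These polynomials in $h_i$ have degree less than $r$, and their differences are still nonconstant. The $o(n)$ constant coordinates contribute a factor of $M^{o(n)}$. After restricting to the coset, the induction hypothesis with rate $R/3r$ gives the bound.
\end{proof}

We are ready to prove the main result.

\begin{theorem}\label{main}
Let $R,\rho\in(0,1)$, $\kappa=\frac{\sin\pi\rho}{\pi\rho}$, and $0<\epsilon<\min\{\kappa,1-\kappa\}$. Let $n>n_0(R,\rho,\epsilon)$, let $p\ge n$ be a prime, and let $C$ be any $[n,k]$-RS code over $\F_p$ with $Rn\le k<n$. Then
$$(\kappa-\epsilon)^k\le\max_{S_1,\ldots,S_n}\mathrm{disc}(C;S_1,\ldots,S_n)\le(\kappa+\epsilon)^k,$$
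where the maximum is over all sets of density at least $\rho$.
\end{theorem}

\begin{proof}
Let $g_i=1_{S_i}/\rho_i$, so that the discrepancy is $|Z_C(g)-1|$. We start with the upper bound. Put $s=\lceil2/R\rceil$, $\kappa'=\kappa+\epsilon/2$, and $K=4/\rho$. Choose $\gamma\in(0,R/2)$ so small that, for large $n$,
\begin{equation}\label{gamma}
(\kappa')^{-\gamma n}\sum_{j<\gamma n}\binom njK^j\le\Big(\frac{\kappa+\epsilon}{\kappa'}\Big)^{Rn/2}.
\end{equation}
Let $\delta\le\epsilon/4$ be as in Theorem \ref{inverse} for $\gamma$ and $\eta=\kappa/2K$. Apply Lemma \ref{reg} to $1_{S_i}$ with $d=0$ and accuracy $\delta\rho/2$, divide by $\rho_i$, and move the mean of the second summand into the first. This gives $g_i=u_i+v_i$ with
$$|u_i|,|v_i|\le K,\qquad\E v_i=0,\qquad\|v_i\|_{[0]}\le\delta,\qquad u_i=1+\sum_{P\in\mathcal P_i}a_{i,P}\big(e_p(P)-\E e_p(P)\big).$$
Here $\mathcal P_i$ is a set of at most $M$ nonzero polynomials of degree at most $s$ with zero constant term, the coefficients are bounded, and $M$ is a constant.

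We claim that $|a_{i,P}|\le\kappa'$ for large $n$. By Weil's bound, $a_{i,P}=\E u_ie_p(-P)+o(1)$, and so $|a_{i,P}|\le|\E_{x\in S_i}e_p(P(x))|+\delta+o(1)$. The first term equals $\E_{x\in S_i}\cos\vartheta(x)$, where $\vartheta(x)$ is $2\pi P(x)/p$ plus a suitable constant. Weil's bound for the multiples of $P$ shows that $\vartheta(x)$ equidistributes modulo $2\pi$, uniformly in $P$. Hence
$$\E_{x\in S_i}\cos\vartheta(x)\le\cos\pi\rho+\frac1\rho\E_{x\in\F_p}\max\{\cos\vartheta(x)-\cos\pi\rho,0\}=\kappa+o(1),$$
which proves the claim.

Expand $Z_C(g)$ according to the set $E$ of indices at which $v_i$ is chosen. By Theorem \ref{inverse}, the terms with $|E|\ge\gamma n$ contribute at most $(2K\eta)^n=\kappa^n$ in total.

Now fix $E$ with $|E|<\gamma n$, and condition on $c_E$. We obtain an RS code $C'$ of dimension $k'=k-|E|$, and the affine substitutions preserve the form of the $u_i$ and the absolute values of their coefficients. Expand $Z_{C'}(u)$ over tuples $P\in\prod_{i\notin E}(\mathcal P_i\cup\{0\})$, where $P_i=0$ stands for the summand $1$. Let $\widetilde{\mathcal E}(P)$ be the average over $C'$ of the product of the centered phases $e_p(P_i)-\E e_p(P_i)$ with $P_i\ne0$. Then $\widetilde{\mathcal E}(0)=1$. By independence, $\widetilde{\mathcal E}(P)=0$ if $P$ has between $1$ and $k'$ nonzero entries. Multiplying out the centered phases, and using Weil's bound and Lemma \ref{ell1}, we get
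$$|Z_{C'}(u)-1|\le(\kappa')^{k'}\sum_P|\widetilde{\mathcal E}(P)|\le(\kappa')^{k'}\Big(1+\frac{Ms}{\sqrt p}\Big)^n\sum_P|\mathcal E_{C'}(P)|\le(\kappa')^{k'}e^{o(n)}.$$
The vector $c_E$ is uniform, so $\E\prod_{i\in E}v_i(c_i)$ equals $1$ for $E=\emptyset$ and $0$ otherwise. The term of $E$ differs from this value by at most $K^{|E|}(\kappa')^{k'}e^{o(n)}$. Summing over $E$ and using \eqref{gamma},
$$|Z_C(g)-1|\le\kappa^n+\Big(\frac{\kappa+\epsilon}{\kappa'}\Big)^{Rn/2}(\kappa')^ke^{o(n)}\le(\kappa+\epsilon)^k,$$
where the last inequality holds for large $n$ because $k\ge Rn$.

For the lower bound, take $b\in C^\perp$ with exactly $k+1$ nonzero coordinates. On its support, the values $b_ic_i$ are uniform subject to having sum zero. Let $I\subseteq\F_p$ be an interval of $\lceil\rho p\rceil$ elements. Put $S_i=\F_p$ outside the support. On the support put $S_i=b_i^{-1}I$, except at one index, where we put $S_i=b_i^{-1}(I+y)$. As a function of $y$, the quantity $Z_C(g)-1$ has a Fourier coefficient of absolute value $|\E_{x\in I}e_p(x)|^{k+1}=(\kappa+o(1))^{k+1}$. Some $y$ therefore gives a discrepancy at least this large.
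\end{proof}

The answer to the question of Sun and Wootters follows at once.

\begin{corollary}\label{opi}
Let $R,\rho\in(0,1)$, let $n>n_0(R,\rho)$, and let $p\ge n$ be a prime. For any distinct $\alpha_1,\ldots,\alpha_n\in\F_p$ and any sets $S_1,\ldots,S_n\subseteq\F_p$ of density at least $\rho$, there is a polynomial $Q$ of degree less than $Rn$ with $Q(\alpha_i)\in S_i$ for all $i$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $k=\lceil Rn\rceil$. The discrepancy is less than $1$, so $C$ meets $S_1\times\cdots\times S_n$.
\end{proof}

\end{document}
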